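\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\bf\Large Polynomial integrals of mechanical systems on the 2-torus with a potential and a magnetic field}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider a particle on the 2-torus with an arbitrary analytic metric, magnetic field and potential. If the potential is a Morse function, we prove that a first integral polynomial in momenta, of any degree, is a polynomial in the energy and at most one further integral, which is linear or quadratic. The same holds for every non-constant potential, except possibly those whose Taylor series at a maximum begins with a definite form of degree at least four.
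\end{abstract}

\section{Introduction}

Which mechanical systems on a closed surface have a second integral polynomial in momenta? For geodesic flows the surface must have genus at most one \cite{Koz,Kol}. On the sphere, rigid body dynamics supplies irreducible integrals of degrees 3 and 4. On the torus it has long been expected that a system with a non-constant potential can only have irreducible integrals of degrees 1 and 2 (see \cite[Section 3]{BMMT}). This is known for a flat metric without magnetic field when the degree is small \cite{Bia,DK,Mir} or the potential is a trigonometric polynomial \cite{KT}.

We study the question for general Lagrangian systems quadratic in velocities, the class considered by Birkhoff \cite{Bir}. Let $z=x+iy$ be a conformal coordinate on $T^2=\C/\Gamma$. The system is given by
$$
H=\frac{p_1^2+p_2^2}{2\Lambda}+V,\qquad \{x,p_1\}=\{y,p_2\}=1,\quad \{p_1,p_2\}=\Omega. \eqno(1.1)
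$$
The conformal factor $\Lambda>0$, the potential $V$, the magnetic field $\Omega$ and the coefficients of all integrals are real analytic functions on $T^2$.

If $\Lambda,V,\Omega$ depend on one variable, there is a linear integral. Quadratic integrals occur for separable systems, and also with a magnetic field, as in the following member of the family found in \cite{DGRW}.

\begin{example}
Let $f(x)$ and $h(y)$ be non-constant periodic solutions of $f''=1-f^2$, $h''=1-h^2$. For $\Lambda=1$, $\Omega=h^2-f^2$, $V=\frac13(f+h)^3$ the system has the integral
$$p_1^2-p_2^2+4h'p_1-4f'p_2+2(f-h)(f+h)^2 .$$
\end{example}

Integrals of systems with gyroscopic forces were studied in \cite{Bol,Ten}. For $V=0$ and $\Omega\not\equiv0$, Agapov and Valyuzhenich showed that an integral of degree $N$ on $N+2$ energy levels forces a linear integral (\cite{AV}, see also \cite{AVS}). The quadratic case had been treated in \cite{ABM,Tai}. By Example 1 this conclusion fails once a potential is allowed. Our main theorem says that the degree can then rise only to two.

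Call a point of global maximum of $V$ \emph{exceptional} if the lowest non-zero homogeneous term of the Taylor series of $V-\max V$ at this point is a definite form of degree at least 4. Morse functions have no such points, and neither does any $V$ whose Hessian matrix is non-zero at its global maxima.

\begin{theorem}
Let $V$ be non-constant and have no exceptional maximum, and let $\Lambda$ and $\Omega$ be arbitrary. If (1.1) has a polynomial integral independent of $H$, then it has an integral $F$ of degree 1 or 2 such that every polynomial integral is a polynomial in $H$ and $F$.
\end{theorem}

With no assumption on the potential we obtain the following statement. We exclude only free motion, where $\Lambda$ and $V$ are constant and $\Omega=0$.

\begin{theorem}
Suppose that on each of uncountably many levels $H=E>\max V$ there is a non-constant polynomial integral; these integrals need not be related to each other. Then there is an integral $F$ on all levels, independent of $H$ and of degree $N\in\{1,2,3,4,6\}$, such that every polynomial integral is a polynomial in $H$ and $F$. If $V$ is constant and $\Omega\not\equiv0$, then $N=1$. If $N=1$, then $\Lambda,V,\Omega$ depend on one variable.
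\end{theorem}

We do not decide whether $N=3,4,6$ can occur when $V$ has an exceptional maximum. The Kozlov conjecture for pure geodesic flows \cite{KD} is also outside the scope of Theorem 1.

In section 2 we state a structure theorem for one energy level and deduce Theorem 2. The key property is that some level of $F$ meets every circle of momenta in $2N$ real points. Sections 3 and 4 show that for $N\ge3$ this structure cannot survive as $E$ decreases to $\max V$, which proves Theorem 1. The structure theorem is proved in the appendix.

Several ideas are borrowed. Bialy and Mironov used the critical values of an integral on the circles of momenta as Riemann invariants, and studied the non-real ones in degrees 3 and 4 \cite{BM1,BM2}. Complexifying the momenta over a real base is the viewpoint of transport twistor spaces \cite{BP} and of the complex eikonal equation \cite{MT}. The series in section 2 is familiar from dispersionless hierarchies; compare \cite{Tai}. Passing to the leading term of an integral, as in section 3, goes back to Poincar\'e and Ziglin.

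\section{Integrability on many energy levels}

Put $\lambda=p_1+ip_2$, $\mu=p_1-ip_2$ and $u=2\Lambda(E-V)$. On the level $H=E$ we have $\lambda\mu=u$, and after a change of time the motion is
$$
\dot z=\lambda,\qquad \dot\lambda=u_{\bar z}-i\Omega\lambda. \eqno(2.1)
$$
For the moment let $u$ be any positive analytic function. On the real level $M=\{|\lambda|^2=u\}$ write $\lambda=\sqrt u\,e^{i\varphi}$. A real polynomial in momenta restricts to
$$
F=\sum_{k=-N}^{N}A_k(z)\lambda^k,\qquad A_{-k}=u^k\bar A_k .
$$
If $A_N\not\equiv0$ we call $N$ the \emph{order} of $F$. It is an integral exactly when, for all $\lambda\ne0$ and $\mu=u/\lambda$,
$$
\lambda F_z+\mu F_{\bar z}+(u_{\bar z}-i\Omega\lambda)F_\lambda=0. \eqno(2.2)
$$
For $N\ge1$ the two highest terms give $(A_N)_z=0$ and $(A_{N-1})_z=iN\Omega A_N$. Hence $A_N$ is constant and $\av\Omega=0$, where $\av{\,\cdot\,}$ is the mean over $T^2$ with respect to $dx\,dy$.

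Suppose that for some $c\in\R$ and all $z$, all $2N$ zeros of the trigonometric polynomial $F-c$ are real. Then the zeros of $F_\varphi$ are real too. List them as a non-decreasing sequence $\varphi_j(z)$ with $\varphi_{j+2N}=\varphi_j+2\pi$. The sum $\varphi_1+\dots+\varphi_{2N}$ is determined modulo $2\pi$ by $A_N$, and we choose the numbering so that it is constant. Then the $\varphi_j$ and the critical values $r_j=F(z,\varphi_j)$ are continuous on $T^2$, and we may assume that
$$(-1)^j(r_j-c)\ge0 .$$
Indeed, the trigonometric polynomials in question form the closure of the connected family of those with simple zeros. We call $F$ \emph{balanced} if such a $c$ exists and the interval $r_j(T^2)$ depends only on the parity of $j$.

\begin{theorem}
Assume that $u$ is non-constant or $\Omega\not\equiv0$. Let $F$ be an integral on $M$ of the least possible order $N\ge1$, with $|A_N|=1$.

(a) Every polynomial integral on $M$ is a polynomial in $F$.

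(b) $A_N^2=(\bar\gamma/\gamma)^N$ for some non-zero $\gamma\in\Gamma$, and $N\in\{1,2,3,4,6\}$.

(c) For large $|f|$ let $\lambda(z)$ be one of the $N$ large roots of $F=f$, and let $P=\av\lambda$. Then $f=A_NP^N+\mathrm{const}+O(1/P)$, and with $\mu=u/\lambda$
$$
\lambda_z-\mu_{\bar z}=-i\Omega. \eqno(2.3)
$$

(d) If $N\ge2$, then $F$ is balanced. The functions $r_j$ are non-constant for at least one parity of $j$, and for both if $N$ is even.
\end{theorem}

\begin{lemma}
For any $u>0$ and $\Omega$, a balanced integral of order $N\ge3$ satisfies $\min r_0>\max r_1$. In particular the critical points $\varphi_j$ are simple and the $r_j$ are analytic.
\end{lemma}

Both statements are proved in the appendix. We also need a standard fact (compare \cite[Lemma 8.7.2]{Hor}).

\begin{lemma}
Let $g(\varphi,t)$ be real analytic near $0\in\R\times\R^n$, and let $g(\varphi,0)$ have a zero of order $k$ at $0$. If the $k$ nearby zeros of $g(\cdot,t)$ are real for all small $t$, then $g=O((|\varphi|+|t|)^k)$. If $\partial g/\partial t_n=0$ for $t_n=0$, it suffices that they are real for $t_n\ge0$.
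\end{lemma}

\begin{proof}
The sum of the squares of these zeros is analytic in $t$ and vanishes at $0$. It is non-negative where the zeros are real, so in both cases its differential at $0$ vanishes. Thus the zeros are $O(|t|)$ where they are real, and the Weierstrass preparation theorem gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Let $N$ be the least positive order of an integral that occurs on uncountably many levels. The function $u$ is constant with $\Omega=0$ on at most one level. By Theorem 3(b) there is an infinite set $\mathcal E$ of levels on which the least order is $N$ and $A_N$ is the same. After a rotation of the coordinate $z$, $A_N=1$.

Substitute $\lambda=P+\alpha_0+\alpha_1P^{-1}+\dots$, with $\av{\alpha_k}=0$, into (2.3). We get
$$
(\alpha_0)_z=-i\Omega,\qquad (\alpha_k)_z=(u\beta_k)_{\bar z},\qquad\text{where } \lambda^{-1}=\sum_{k\ge1}\beta_kP^{-k}.
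$$
Here $\beta_k$ is a polynomial in $\alpha_0,\dots,\alpha_{k-2}$. For every $E$ these equations determine the $\alpha_k$ uniquely. By induction $\alpha_k$ is analytic in $z$ and polynomial in $E$ of degree at most $(k+1)/2$. Inverting the series gives $P^N=\sum_{k\le N}B_k(z,E)\lambda^k$ with $\deg_EB_k\le(N-k)/2$. Therefore
$$
F=2\Re\sum_{k=1}^NB_k(z,H)\lambda^k+\Re B_0(z,H)
$$
is a polynomial in momenta of degree $N$. By Theorem 3(c) it agrees on each level in $\mathcal E$ with the given integral, up to a constant. The polynomial $\{F,H\}$ thus vanishes on infinitely many levels, hence identically. Moreover $F$ has the least possible order on all but countably many levels $E>\max V$.

Let $F'$ be any polynomial integral of (1.1), of order $n$ on a generic level. Its leading coefficient is a polynomial $A(E)$. By Theorem 3(a), $N$ divides $n$ and $A$ is real. Subtracting $A(H)F^{n/N}$ lowers the order, so $F'\in\R[H,F]$ by induction.

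If $N=1$, then $F=2p_1+A_0(z)$, and (2.1) gives $u_x=0$ for all $E$, $(A_0)_x=0$ and $(A_0)_y=-2\Omega$. So the system depends only on $y$. Finally, if $V$ is constant and $N\ge2$, then Lemma 3 below gives $\alpha_0=0$, so $\Omega=0$.
\end{proof}

From now until the appendix, $F$ is the integral just constructed. We normalize $\max V=V(0)=0$ and put $u_0=-2\Lambda V\ge0$. We also subtract $\Re B_0(0,H)$ from $F$, so that $F$ has mean zero on every circle over $z=0$. Let $F_d$ be the part of $F$ of degree $d$ in the momenta.

\begin{lemma}
If $N\ge2$, then $F$ is balanced on every level $E\ge0$, and
$$
|c(E)|\le CE^{N/2},\qquad |F_d|\le Cu_0^{(N-d)/2}|p|^d,\qquad |\alpha_0|\le C\sqrt{u_0}. \eqno(2.4)
$$
If $N\ge3$, then $T(\varphi)=F_N(0;\cos\varphi,\sin\varphi)$ has $2N$ simple critical points, and each of its local maxima is higher than each of its local minima.
\end{lemma}

\begin{proof}
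By Theorem 3(d), $F$ is balanced for a dense set of $E>0$, and this property passes to limits. For $E=0$ we set $r_j=F(z,0)$ where $u_0=0$. Factoring $F-c$ into sines gives $|F-c(E)|\le4^Nu^{N/2}$ on the level $E$. Averaging over the circle above $z=0$ gives the first bound. Hence $|F|\le C|p|^N$ whenever $|p|^2\ge u_0(z)$, and interpolation on $\sqrt{u_0}\le|p|\le2\sqrt{u_0}$ gives the second. The third follows by taking a Fourier coefficient on the level $E=0$, since $A_{N-1}=-N\alpha_0$.

Letting $E\to\infty$ in $E^{-N/2}F$ shows that $F_N$ is a balanced integral of (2.1) with $u=2\Lambda$ and $\Omega=0$. Lemma 1 applies to it.
\end{proof}

It remains to exclude $N\ge3$ under the hypotheses of Theorem 1. Either the leading form of $u_0$ at some maximum of $V$ vanishes on a real line, or all global maxima are nondegenerate.

\section{Degenerate maximum}

Assume that $N\ge3$ and that the leading form of $u_0$ at $z=0$, of even degree $n$, vanishes on a line. After a rotation this form is $bx^{2m}y^{n-2m}+O(x^{2m+1})$ with $b>0$ and $m\ge1$. Fix an integer $k>2m$, put $2s=kn+2m$, and rescale:
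$$
x=\tau^{k+1}X,\qquad y=\tau^k+\tau^{k+1}Y,\qquad p=\tau^sv,\qquad 2\Lambda(0)E=\tau^{2s}.
$$
We obtain a system (2.1) with data $\tau^{-2s}u$ and $\tau^{k+1-s}\Omega$, and with the integral $\tau^{-Ns}F$. We have $\tau^{-2s}u_0=bX^{2m}+O(\tau)$. By (2.4) the rescaled data, the rescaled integral and $\tau^{-s}\alpha_0$ are analytic at $\tau=0$. Their Taylor coefficients in $\tau$ are polynomials in $X,Y,v$.

A polynomial in $X,Y$ bounded by $C|X|^l$ is a multiple of $X^l$. So (2.4) shows that at $\tau=0$
$$
u=1+bX^{2m},\qquad \Omega=\kappa mX^{m-1}\quad(\kappa\in\R),
$$
and that the limit integral $F^0$ does not depend on $Y$ and equals $F_N(0;v)$ at $X=0$. The limit system has the linear integral $L=v_2+\kappa X^m$, and on its energy level
$$
v_1^2=R(X,L):=1-L^2+2\kappa LX^m+(b-\kappa^2)X^{2m}.
$$
Write $F^0=\Phi(X,L)+v_1\Psi(X,L)$ with polynomials $\Phi,\Psi$. Conservation of $F^0$ gives $\Phi_X=0$ and $(R\Psi^2)_X=0$. Since $R$ depends on $X$, we get $F^0=\Phi(L)$.

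In particular $T(\varphi)=\Phi(\sin\varphi)$. By Lemma 3, $\Phi'$ has $N-1$ simple zeros, all in $(-1,1)$. For each such zero $\ell$ we have
$$
R(X,\ell)\ge0\quad\text{for all }X\in\R, \eqno(3.1)
$$
because all zeros of $F^0_\varphi=v_1\Phi'(L)$ on every circle are limits of real zeros.

The critical point $L=\ell$, $v_1>0$ is simple at $X=0$. It therefore continues analytically to small $(\tau,X,Y)$, with critical value
$$r=\sum_{i\ge0}\rho_i(X,Y)\tau^i .$$
By implicit differentiation each $\rho_i$ is rational in $X$, $Y$ and $\sqrt R$.

We can choose $\ell\ne0$ so that some $\rho_i$ is non-constant. Indeed, for $\tau>0$ the function $r$ is a rescaled $r_j$, which is analytic on $T^2$ by Lemma 1. Theorem 3(d) applies for all but countably many $\tau$. If $N$ is even, any non-zero $\ell$ will do. If $N$ is odd, then $\Phi'$ is even, so none of its simple zeros is $0$. Two consecutive zeros correspond to indices $j$ of both parities, and one of them will do.

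By (2.2), $v\cdot\nabla r=0$, where $v$ is the critical momentum. The first non-constant coefficient $\rho$ therefore satisfies $\sqrt R\,\rho_X+(\ell-\kappa X^m)\rho_Y=0$, where now $R=R(X,\ell)$. Since $\rho$ is algebraic, so are its level curves. Thus
$$
\int\frac{\ell-\kappa X^m}{\sqrt R}\,dX \eqno(3.2)
$$
is an algebraic function of $X$. We show that this is false.

As a polynomial in $t=X^m$, $R$ is non-constant and does not vanish at $0$. If it has a double zero $t_0$, then $(\ell-\kappa t_0)^2=1+bt_0^2\ne0$. The integrand is then rational with simple poles, and (3.2) contains logarithms.

Otherwise $R$ has simple zeros in $X$. An algebraic primitive must have the form $g\sqrt R+\mathrm{const}$ with $g$ rational, so
$$
g'R+\tfrac12gR'=\ell-\kappa X^m .
$$
A pole of $g$ would give a pole on the left. Hence $g$ is a polynomial, and the left side has degree $\deg g+\deg R-1$. There are two cases.
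\begin{itemize}
\item If $b\ne\kappa^2$, then $m=1$ and $g$ is constant. Comparing coefficients gives $g\kappa=1$ and $g(b-\kappa^2)=-\kappa$, so $b=0$, which is false.
\item If $b=\kappa^2$, then $m$ is even by (3.1), and $g=g_1X+g_0$. The coefficients of $1$ and $X^m$ give $g_1(1-\ell^2)=\ell$ and $g_1(m+2)\ell=-1$. Hence $(m+2)\ell^2=\ell^2-1$, which is impossible.
\end{itemize}
So $N\le2$ in the case of this section.

\section{Nondegenerate maxima}

Assume that $N\ge3$ and that all global maxima of $V$ are nondegenerate. We first work near one of them, placed at $z=0$.

Let $K=\frac12(|p|^2-Q(z))$, where $Q$ is the quadratic part of $u_0$. This is the Hamiltonian of the linearization of (2.1). By (2.4) the Taylor series of $F$ in $(z,p)$ begins with a form $F^0$ of degree $N$. It is an integral of the linearized system, and $F^0(0,p)=F_N(0;p)$. Rescaling and passing to a limit, we find $c^0\in\R$ such that $F^0-c^0K^{N/2}$ has only real zeros on every circle $z=\mathrm{const}$, $K=\mathrm{const}\ge0$ of positive radius.

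\begin{lemma}
The eigenvalues of the equilibrium are $\pm s_1,\pm s_2$ with $0<s_1\le s_2$.
\end{lemma}

\begin{proof}
Over $z=e^{i\theta}$, the zeros of $F^0$ on $K=0$ have constant sum modulo $2\pi$. They can therefore be numbered as continuous periodic functions $\varphi(\theta)$, and one of them satisfies $\varphi\equiv\theta \pmod{2\pi}$ somewhere. By Rellich's theorem, the real zeros of an analytic one-parameter family with only real zeros can locally be chosen analytic. So an analytic branch passes through this point. It defines a vector field, homogeneous of degree one, whose graph is invariant and which points outwards along a ray. This gives a positive eigenvalue. The characteristic polynomial is even, with constant term $\det Q>0$, and the claim follows.
\end{proof}

The form $K$ vanishes on the stable and unstable planes and is positive on the plane $z=0$. Hence the local unstable and stable manifolds are analytic graphs $\lambda=w^\pm(z)$. Each of $w^\pm$ has winding number $1$ around $0$, and $H=F=0$ on both graphs. Let $m^\pm$ be the multiplicity of $w^\pm(z)$ as a zero of $F$ on the level $H=0$, for generic $z$.

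\begin{lemma}
$m^\pm\ge N/2$.
\end{lemma}

\begin{proof}
We treat $w=w^+$ and $m=m^+$; the other case follows by reversing time. Let $D(z)$ be the restriction of $\partial_\varphi^mF$ to the graph of $w$. It is analytic, non-zero and $O(|z|^N)$. The flow (2.1) preserves $dx\,dy\,d\varphi$, so $\psi=\varphi-\arg w$ obeys $\dot\psi=-(\operatorname{div}w)\psi+O(\psi^2)$. Since $F=D\psi^m/m!+\dots$ is conserved,
$$
w\cdot\nabla D=m(\operatorname{div}w)D .
$$
Thus the leading form of $D$, of degree $n\ge N$, is an eigenfunction of the linear part of $w$ with eigenvalue $m(s_1+s_2)$. If $s_1=s_2$, then $n=2m$ and we are done.

Let $s_1<s_2$. Choose linear coordinates in which $K=s_1\xi_1\eta_1+s_2\xi_2\eta_2$, $\dot\xi_i=s_i\xi_i$ and $\dot\eta_i=-s_i\eta_i$. The leading form of $D$ is a multiple of $\xi_1^i\xi_2^j$, where
$$
i+j=n,\qquad (m-i)s_1=(j-m)s_2. \eqno(4.1)
$$

We claim that at the points $\xi_2=\pm1$, $\xi_1=\eta_1=\eta_2=0$, the zero of $F^0$ on the circle of momenta has multiplicity at most $N$. Suppose not. Put $\xi_2=\pm1$, give $\xi_1,\eta_1$ weight 1, and give $\eta_2$ weight 2. Lemma 2 with $t_n=\sqrt K$ shows that $F^0-c^0K^{N/2}$ has no terms of weight at most $N$. In particular $c^0=0$ if $N$ is odd. A monomial $\xi_1^{a_1}\xi_2^{a_2}\eta_1^{b_1}\eta_2^{b_2}$ of degree $N$ has weight $N+b_2-a_2$, so the remaining monomials have $b_2>a_2$. They are conserved, so
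$$(a_1-b_1)s_1=(b_2-a_2)s_2 .$$
Hence $a_1\ge2$. Equality forces $b_1=0$ and $b_2-a_2=1$, so it requires $N$ odd. Now put $z=0$. For even $N$, the function $T-\mathrm{const}$ is divisible by the cube of a linear form in $(\cos\varphi,\sin\varphi)$. For odd $N$, the odd function $T$ is divisible by the square of such a form, so it has a local maximum and a local minimum of height $0$. Both contradict Lemma 3, and the claim follows.

Now let $z$ go once round a small circle about $0$, on the level $H=0$. The sum of the arguments of all $2N$ zeros of $F$ does not change, while $\arg w$ increases by $2\pi$. So, counted with signs, $w$ overtakes the other $2N-m$ zeros $(2N-m)+m=2N$ times.

An overtaking can happen only at a zero of $D$, hence only near one of the four rays $\xi_1\xi_2=0$. Near each ray $\xi_1=0$, at most $N-m$ other zeros are close to $w$ by the claim, and each contributes at most $1$. Near each ray $\xi_2=0$, the function $D$ has at most $j$ zeros on the circle, counted with multiplicity. Where $k$ other zeros meet $w$, the function $D$ vanishes to order at least $k$ by Lemma 2. Therefore $2N\le2(N-m)+2j$, that is, $j\ge m$. By (4.1), $m-i\ge j-m$, and so $N\le n\le2m$.
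\end{proof}

We now use the topology of the torus. On the level $H=0$ consider $\mathcal P=\lambda^NF$. It is a monic polynomial in $\lambda$ of degree $2N$, with analytic coefficients on $T^2$ and constant term $u_0^N$. All its roots have modulus $\sqrt{u_0}$. By a \emph{factor} we mean a monic divisor with analytic coefficients. The rings of analytic germs are factorial, so square-free parts of $\mathcal P$ and its greatest common divisors with other such polynomials are factors.

\begin{lemma}
At every maximum $m^+=m^-=N/2$. Every factor of $\mathcal P$ of positive degree defined on all of $T^2$ has $w^+$ or $w^-$ as a root near some maximum.
\end{lemma}

\begin{proof}
Near a maximum, the constant term of a factor of degree $d$ has modulus $u_0^{d/2}$. Its leading form thus has degree $d$ and no zeros outside the origin, so its winding number is at least $-d$. Write $\mathcal P=(\lambda-w^+)^{m^+}(\lambda-w^-)^{m^-}\mathcal P'$. Since $u_0^N$ has winding number $0$, Lemma 5 gives
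$$
0\ge m^++m^--(2N-m^+-m^-)\ge0 .
$$
So $m^\pm=N/2$, and every factor of $\mathcal P'$ of degree $d$ has winding number exactly $-d$. For a global factor the winding numbers at all the maxima add up to zero. This gives the second statement.
\end{proof}

Apply Lemma 6 to the square-free decomposition of $\mathcal P$. It shows that $N$ is even and
$$\mathcal P=\mathcal G^{N/2},$$
where $\mathcal G$ is square-free of degree 4.

Suppose that $N\ge6$. On the connected set $u_0>0$, order the arguments of the roots of $\mathcal G$ so that their sum is constant. Repeating each of them $N/2\ge3$ times gives the ordered zeros of $F$, which interlace with the $\varphi_j$. Hence two consecutive functions $r_j$ vanish identically. Since $F$ is balanced, all $r_j$ vanish and $F=0$ on the level, which is absurd.

Suppose that $N=4$. On the level $H=0$ the square of $\lambda^{-2}\mathcal G$ is real, so $F=\pm G^2$ there, where $G$ is a real quadratic polynomial in momenta of order 2. Changing the sign of $F$ if necessary, we have
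$$F=G^2+HF',\qquad \deg F'\le2 .$$
We take $G=2\Re(g_2\lambda^2+g_1\lambda)+g_0$, so that $g_1=O(\sqrt{u_0})$ and $g_0=O(u_0)$. Then $F$ and $G^2$ vanish to fourth order at the equilibria over the maxima, and so $F'$ vanishes there.

Since $G$ is conserved on $H=0$, we have $\{G,H\}=HG'$ with a polynomial $G'$. Then $\{F,H\}=0$ gives $\{F',H\}=-2GG'$. So $F'$ is conserved on the graphs of $w^\pm$, and therefore vanishes on them. Apply Lemma 6 to the quotient of $\mathcal G$ by its greatest common divisor with $\lambda^2F'$. This quotient must be $1$, so $F'=h(z)G$ on $H=0$. Consequently
$$
F=\tilde G^2+h_1(z)H^2,\qquad \tilde G=G+\tfrac12hH,\qquad 2\tilde G\{\tilde G,H\}=-H^2\{h_1,H\}.
$$
Where $u_0>0$, the quadratic polynomial $\tilde G$ is coprime to $H$. It therefore divides the linear polynomial $\{h_1,H\}$, which must vanish. Thus $\tilde G$ is an integral of order 2 on all levels, contrary to the choice of $N$.

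Hence $N\le2$. Together with Theorem 2 and section 3, this proves Theorem 1.

\section{Appendix}

Here we prove Theorem 3 and Lemma 1. Let $u>0$, and let $F$ be a real integral of order $N\ge1$ with $|A_N|=1$. We do not assume that $N$ is least until Lemma 9. A complex momentum $p$ with $\lambda\mu=u$ is called \emph{outer} if $|\lambda|>|\mu|$ and \emph{inner} if $|\lambda|<|\mu|$. Otherwise it is real. Conjugation of $p$ exchanges the outer and inner kinds.

\begin{lemma}
There is a finite set $S=\bar S\subset\C$ such that for $f\notin S$ every multiple root of $F(z,\cdot)=f$ is a real momentum, is exactly double, and has $dF\ne0$.
\end{lemma}

\begin{proof}
Outside a proper analytic subset $\Delta\subset T^2$, the critical points of $F(z,\cdot)$ are locally analytic in $z$. By (2.2) each critical value $r(z)$ satisfies $\lambda r_z+\mu r_{\bar z}=0$. At an outer critical point with $dr\ne0$, the map $r$ is thus an orientation-reversing local diffeomorphism.

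Suppose that such a point exists. Choose a non-real value $f$ taken by $r$ near it, regular for all branches and not a critical value over $\Delta$. For non-real $f$ no root is real, so there are $N$ outer roots for every $z$. Their discriminant is a complex function on $T^2$. Near each of its zeros it is a non-vanishing multiple of a product of factors $r-f$. So it has zeros, all of negative index, which is impossible on a closed surface.

Hence the critical values at non-real critical points are locally constant off $\Delta$. These points form a relatively compact semianalytic set, with finitely many components, so by continuity they give finitely many values on all of $T^2$. Let $S$ consist of these values and of the finitely many critical values of $F$ on $M$.

At a real multiple root with $f\notin S$ we have $F_\varphi=0$ and $\nabla_zF\ne0$ in the coordinates $(z,\varphi)$. The equation $\dot F=0$ gives $p\cdot\nabla_zF=0$. Differentiating it in $\varphi$ shows that the derivative of $F_\varphi$ along the flow is $-p^\perp\cdot\nabla_zF\ne0$. All nearby zeros of $F_\varphi$ are real, so Lemma 2 forces $F_{\varphi\varphi}\ne0$.
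\end{proof}

\paragraph{Sheets.}
Let $\mathcal D$ be the upper half-plane, cut along vertical rays going up from its points in $S$. For $f\in\mathcal D$ all roots of $F=f$ are simple, and for large $f$ they are single-valued in $z$. They therefore form $2N$ \emph{sheets} $p_a(z,f)$ on $T^2\times\mathcal D$, of which $N$ are outer and $N$ are inner. The sheets extend continuously to the boundary of $\mathcal D$. Differentiating $F=f$ and using (2.2) shows that each satisfies (2.3). Put
$$I_a(f)=\av{p_a}\in\C^2 .$$

By a \emph{section} we mean an outer sheet, or the conjugate of an inner sheet, taken at an interior or boundary value of $f$. For two sections $p,p'$ the form $(p-p')\cdot(dx,dy)$ is closed by (2.3). So the non-constant Fourier coefficients of $\lambda-\lambda'$ and $\mu-\mu'$ have equal moduli, and Parseval's identity gives
$$
|\av{\lambda-\lambda'}|^2-|\av{\mu-\mu'}|^2=\Big\langle|\lambda-\lambda'|^2\Big(1-\frac{|\mu\mu'|}{|\lambda\lambda'|}\Big)\Big\rangle. \eqno(5.1)
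$$
The left side equals $4\det(\Im(I-I'),\Re(I-I'))$, where $I=\av p$ and $I'=\av{p'}$. The integrand on the right is non-negative. This gives a uniqueness property.

\smallskip
(U) \emph{If $\Im I=\Im I'$, or if $I\cdot\gamma=I'\cdot\gamma$ for a real vector $\gamma\ne0$, then at each point either $p=p'$ or both are real.}

\paragraph{Folds and reflections.}
At $f\in\R\setminus S$ a sheet has one of three types, locally constant in $f$. It is \emph{real} if it is real everywhere, \emph{complex} if it is real nowhere, and \emph{folded} otherwise. By Lemma 7 a folded sheet $a$ meets a sheet $a'$ of the opposite kind along a smooth simple closed curve $r=f$, which separates its real and non-real parts locally. The vector field $\Re p_a$ has no zeros and is tangent to this curve. Hence the curve has a non-zero class $\gamma\in\Gamma$, which we call a \emph{fold direction}.

The closed form defined by $p_a-p_{a'}$ vanishes on the curve. So $I_a\cdot\gamma=I_{a'}\cdot\gamma$ on an interval of real $f$, and therefore on $\mathcal D$. For real $f$ in this interval the common value is real. By (U), $p_{a'}=\bar p_a$ wherever either is non-real.

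For large $f$, each $I_a$ is a Laurent series in $f^{1/N}$. Its leading coefficient $\omega_a$ is an isotropic vector, and the $\omega_a$ are distinct. Continuing our identity around $f=\infty$, we find for \emph{every} sheet $a$ a sheet $s_\gamma a$ of the opposite kind with
$$
I_{s_\gamma a}\cdot\gamma=I_a\cdot\gamma. \eqno(5.2)
$$
There are exactly two isotropic vectors with a given non-zero product with $\gamma$, and the reflection in the line $\R\gamma$ exchanges them. So no third sheet has the same function $I\cdot\gamma$, and $s_\gamma$ acts on the $\omega_a$ as this reflection. The group $W\subset O(2)$ generated by the $s_\gamma$ acts freely on the sheets. The leading terms of (5.2) also give $A_N^2=(\bar\gamma/\gamma)^N$.

\begin{lemma}
For every real $f$, the set of sheets that are real everywhere is $W$-invariant. For $f\in\R\setminus S$, all sheets in a $W$-orbit have the same type.
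\end{lemma}

\begin{proof}
The first statement follows from (5.2) and (U). It remains to exclude that $b$ is complex while $a=s_\gamma b$ is folded. The fold direction $\gamma'$ of $a$ is then not parallel to $\gamma$, since otherwise $a$ would meet $b$ along its fold.

On an interval of real $f$ we have $\bar p_b=p_{b'}$ for a sheet $b'$. Put $a'=s_\gamma b'$. Then $a$ and $a'$ are of opposite kinds, and $I_{a'}\cdot\gamma=\bar I_a\cdot\gamma$ on the interval. Suppose that $a$ is outer; the other case is symmetric. By (U), $p_a=\bar p_{a'}$ wherever either is non-real, and hence on the fold curve. So $I_a-\bar I_{a'}$ is orthogonal to both $\gamma$ and $\gamma'$, and vanishes on the interval. Thus $\overline{I_{a'}(\bar f)}$ is the analytic continuation of $I_a(f)$.

Apply (5.1) to $p=p_a(f+it)$ and $p'=\overline{p_{a'}(f+it)}$. The left side is $O(t^2)$. Take a small disc on which $p_a(f)$ is a simple real root. There $p_{a'}(f)$ is a different real root, and $1-|\mu/\lambda|\ge Ct$ with $C>0$. So the right side is at least a positive multiple of $t$, a contradiction.
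\end{proof}

\begin{lemma}
Under the hypotheses of Theorem 3, $W$ is transitive on the sheets.
\end{lemma}

\begin{proof}
By Riemann's existence theorem, there are only finitely many coverings of the sphere of given degree branched over $S\cup\{\infty\}$. If there were no folds, all critical values would lie in $S$. Since $A_N$ is fixed, all $A_k$ would be constant. Then $u$ would be constant and $\Omega=0$, which is excluded. So $W$ contains a reflection, and each orbit has $n$ outer and $n$ inner sheets for some $n$.

Fix $z$. The monodromy of the roots of $F(z,\cdot)=f$ is composed of permutations of two sorts. Those of the first sort come from loops around points of $S$ in the upper half-plane. They preserve (5.2), so they commute with $W$. Those of the second sort are the conjugations $\iota_f$ of the roots at real non-critical values $f\notin S$. Such an $\iota_f$ keeps a real or folded sheet in its orbit. On complex sheets it commutes with $W$, by (5.2). By Lemma 8, $\iota_f$ therefore permutes the orbits, in a way that is locally constant on $\R\setminus S$.

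So the orbits are blocks for the monodromy, and $F(z,\cdot)=\Pi_z\circ G_z$, where $\deg G_z=2n$ and $\Pi_z$ is branched only over $S\cup\{\infty\}$. Each block contains sheets of both kinds, so $G_z(0)=G_z(\infty)$. We may thus take $G_z=\lambda^n+\dots$ to be a Laurent polynomial of order $n$, and $\Pi_z(t)=A_Nt^{N/n}+O(t^{N/n-2})$ to be a polynomial.

There are finitely many possible $\Pi_z$, so one of them, $\Pi$, occurs for a set of $z$ of positive measure. Expand $G=\Pi^{-1}(F)$ at $\lambda=\infty$. Its coefficients are analytic in $z$. Those of $\lambda^k$ with $k<-n$ vanish on that set, hence everywhere. The real or the imaginary part of $G$ is then a non-constant integral of order at most $n$. So $n=N$.
\end{proof}

\paragraph{Proof of Theorem 3(a).}
Let $F'$ be another integral, and let $g_a$ be its restriction to the sheet $a$. Then $\lambda(g_a)_z+\mu(g_a)_{\bar z}=0$. In the expansion of $g_a$ in powers of $f^{1/N}$, the first non-constant coefficient would be holomorphic or antiholomorphic on $T^2$. So $g_a$ depends only on $f$. Two sheets meeting along a fold have the same $g_a$, and continuation around $\infty$ gives $g_{s_\gamma a}=g_a$ for all $a$. By Lemma 9, $F'=g(F)$ for a single rational function $g$, which has no finite poles. \qed

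\begin{lemma}
Under the hypotheses of Theorem 3, if $N\ge2$, then all sheets are real at some $c\in\R$.
\end{lemma}

\begin{proof}
By Lemmas 8 and 9 it suffices to find one real section. Suppose there is none. Let $B\subset\R^2$ be the set of vectors $\Im I$ of all sections. It is closed, since $|\Im I|\to\infty$ as $f\to\infty$.

Take a section on which $F=f\notin S$. If it is nowhere real, it continues holomorphically to all nearby values of $f$. If it is folded, use the outer sheet of the fold above the real axis and the conjugate of the inner one below it. Their imaginary parts agree on the axis. In both cases we get a continuous map $f\mapsto\Im I$ of a disc into $B$. It is injective by (U), hence open. So $B$ has finite boundary and non-empty interior, which forces $B=\R^2$.

Take a section $p$ with $\Im I=0$. Then $\Im p$ is the gradient of a periodic function and vanishes somewhere, so the value $f$ is real. By (5.2), (U) and Lemma 9, all $N$ outer sheets coincide with $p$, and all inner sheets with $\bar p$, on the open set where $p$ is non-real. There $(F-f)^{1/N}$ is a Laurent polynomial of order one. As in Lemma 9, this then holds everywhere and gives an integral of order one, contrary to $N\ge2$.
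\end{proof}

\paragraph{Numbering of the sheets.}
Let $F$ be any integral for which $F-c$ has only real zeros. All its critical values are real, so the roots over the upper half-plane can be numbered continuously in the coefficients, starting from a shifted $\cos N\varphi$. For even $j$ and $f>c$, the roots numbered $j-1$ and $j$ are real if $f\le r_j(z)$ and meet at $\varphi_j$ when $f=r_j(z)$. For $f>r_j(z)$ they are non-real and conjugate, because there are no further critical points for them to reach. As $f\to+\infty$, the outer one has $\arg\lambda\to\theta_j=\theta_0+\pi j/N$. The same holds for odd $j$ with the inequalities reversed.

Hence, for even $j$ and $c<f\notin S$, the sheets $j-1$ and $j$ are real, folded or complex according as $f$ lies below, inside or above $r_j(T^2)$, and symmetrically for odd $j$. If $r_j$ is non-constant, its level curves are folds with some direction $\gamma_j$. By (5.2), $I_j\cdot\gamma_j$ is real for large real $f$ of the appropriate sign. So
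$$
\gamma_j\ \text{ is parallel to }\ e^{i\theta_j}. \eqno(5.3)
$$
All fold directions arise in this way.

\paragraph{Proof of Theorem 3(b)--(d).}
The formula for $A_N$ and equation (2.3) have been proved, and for $N=1$ nothing else is needed. Let $N\ge2$. By Lemmas 8 and 9 all sheets have the same type at each $f\in\R\setminus S$. With Lemma 10 and the description above, this shows that $F$ is balanced. Folds exist, so the $r_j$ are non-constant for some parity. If $N$ is even, the lines (5.3) of one parity generate a group of order $N$, whereas $|W|=2N$. This proves (d). It also shows that all $N$ lines $\R e^{i\theta_j}$ are fold directions.

Write $e^{i\theta_j}=t_j\gamma_j$ with $t_j\in\R$ and $\gamma_j\in\Gamma$. For $N\ge3$, the relation
$$t_{j-1}\gamma_{j-1}+t_{j+1}\gamma_{j+1}=2\cos(\pi/N)\,t_j\gamma_j$$
shows that $2\cos(\pi/N)\,t_j/t_{j\pm1}$ is rational. Hence $4\cos^2(\pi/N)$ is rational and $N\in\{3,4,6\}$. This proves (b).

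For (c), fix $f$ and a sheet $a$. Regard (5.2), for all $N$ reflections, as a linear system for the function $g\mapsto I_{ga}$ on $W$. The values at the identity and at two reflections involve four parameters. They determine the values at all rotations, and then at all reflections. The functions $e+gy$ with $e,y\in\C^2$ form a four-dimensional space of solutions, so $I_{ga}=e+gy$.

The vector $e$ is the average of all the $I_a$, and by Vieta's formulas it does not depend on $f$. It is also the average over the outer sheets, where $\mu\to0$ as $f\to\infty$, and over the inner sheets, where $\lambda\to0$. So $e=0$. The values of $P$ on the outer sheets thus differ by $N$th roots of unity. Hence $P^N$ is single-valued near $f=\infty$, and $A_NP^N=f+\mathrm{const}+O(1/f)$. \qed

\paragraph{Proof of Lemma 1.}
Suppose that $\min r_0=\max r_1=c$. The $r_j$ are not all constant, since $F\not\equiv c$. Choose $i<i'\le i+2$ such that $r_i$ and $r_{i'}$ are non-constant and $r_j\equiv c$ for $i<j<i'$. For generic $f,f'$ in their ranges, the sets $r_i=f$ and $r_{i'}=f'$ contain closed curves. By (5.3) and $N\ge3$ these have independent classes, so they intersect. Letting $f,f'\to c$, we find a point where $r_i=\dots=r_{i'}=c$, and hence $\varphi_i=\dots=\varphi_{i'}$.

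By Lemma 2, the multiplicity of this zero of $F-c$ is its order of vanishing on $M$, which is constant along the trajectory through it. So the same critical points stay merged along the whole trajectory, and $r_i=r_{i'}=c$ on it. The projection of the trajectory thus avoids two closed curves of independent classes, and its lift to the plane is bounded. But this lift is an integral curve of the continuous vector field $\sqrt u\,e^{i\varphi_i(z)}$, which has no zeros. This contradicts the Poincar\'e--Bendixson theorem for continuous fields \cite[Chapter VII]{Har}. \qed

\end{document}
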